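# Bose–Einstein Condensates in Time Dependent External Fields beyond the Gross–Pitaevskii Scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ bosons with scattering length of order $N^{\kappa-1}$ in a time dependent external field. Here $\kappa=0$ is the Gross–Pitaevskii scaling and $\kappa=2/3$ is the thermodynamic limit. For every $0<\kappa<2/3$ we construct a nonnegative, almost stationary state and follow it in norm after the field is changed, for the times in which sound crosses the gas. The gas stays completely condensed. The condensate obeys the Gross–Pitaevskii equation if $\kappa<1/2$. For $\kappa\ge1/2$ it does not: it acquires an additional phase, whose leading term we compute.

## 1 Introduction

This paper is about the motion of a condensate whose trap is deformed, when the cloud is much larger than its healing length. This is the Thomas–Fermi regime, in which most experiments take place.

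We consider $N$ bosons on the unit torus $\mathbb T^3$, with
$$i\hbar\partial_t\Psi_t=H_t\Psi_t,\qquad H_t=\sum_j\big(-\hbar^2\Delta_j+A_t(x_j)\big)+\hbar^2\sum_{j<k}N^{2-2\kappa}V\big(N^{1-\kappa}(x_j-x_k)\big).\tag{1}$$
The potential $V\in C_c^\infty(\mathbb R^3)$ is radial, nonnegative, nonzero and of arbitrary size. Let $f$ solve $(-2\Delta+V)f=0$ with $f=1-a/|x|$ for large $|x|$, and put $g=\int Vf=8\pi a$. The two small parameters are
$$\hbar=N^{-\kappa/2},\qquad \varepsilon=N^{3\kappa/2-1}.$$
Up to constants, $\hbar$ is the healing length and $\varepsilon^2$ is the gas parameter. Sound crosses the gas in a time of order one.

One wants to know whether the one particle density matrix $\gamma_t$ of $\Psi_t$ stays close to a projection $|\varphi_t\rangle\langle\varphi_t|$, and whether $\varphi_t$ solves the Gross–Pitaevskii equation
$$i\hbar\partial_t\varphi=(-\hbar^2\Delta+A_t+g|\varphi|^2)\varphi.\tag{2}$$
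The Lee–Huang–Yang correction [17] changes the chemical potential by order $\varepsilon$, and hence the phase by order $\varepsilon/\hbar=N^{2\kappa-1}$. So (2) can be expected only for $\kappa<1/2$, although condensation should persist for all $\kappa$.

For $\kappa=0$ both questions were answered by Erdős, Schlein and Yau [2], and with time dependent fields by Pickl [1]. Rates and a norm approximation are given in [3, 4]. Grönwall arguments on the healing time lose a factor $e^{C/\hbar}$, so they do not reach $\kappa>0$. For soft potentials, condensation has been propagated in restricted ranges of large coupling or large volume [5, 6]. Modulated energies give convergence of the mass and momentum densities [7], which does not imply phase coherence. Chong, Shen and Zhang [8] derive the Euler equations for interactions scaled as in (1). Their method does not allow $\hbar$ to be a power of $N$, and they state this case as an open problem.

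More is known in equilibrium. Energy methods give condensation up to slightly beyond $\kappa=2/5$ [9], and the preprints [10] prove it for ground states in the thermodynamic limit.

We shall treat all $0<\kappa<2/3$, for initial states which we construct. We know of no earlier result on the propagation of condensation under (1) for any $\kappa>0$.

## 2 Formulation of the Problem

### 2.1 The method

Let $A$ be smooth, with $A_t=A_0$ for $t\le0$. Choose $\mu$ such that $\rho_0=(\mu-A_0)/g$ has integral one, and assume $\rho_0>0$. Let $(\rho,\theta)$ solve
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \partial_t\theta+|\nabla\theta|^2+A+g\rho=0,\qquad v=2\nabla\theta,$$
with $(\rho,\theta)=(\rho_0,-\mu t)$ for $t\le0$. Let $T$ be any time up to which this solution is smooth and $\rho>0$.

In the proofs we measure lengths and times in units of $\hbar$. The torus $\Lambda$ then has side $L=1/\hbar$, and the interaction is $V_\varepsilon=\varepsilon^{-2}V(\cdot/\varepsilon)$. The functions $\rho,\theta,v$ are evaluated at $(t/L,x/L)$, and the number density is $n=\rho/\varepsilon$. On functions of any number of variables put
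$$D=\partial_t+\sum_jv(x_j)\cdot\nabla_j,\qquad\Delta^\rho=\sum_j\rho(x_j)^{-1}\nabla_j\cdot\rho(x_j)\nabla_j,\qquad\Gamma(S,S')=\sum_j\nabla_jS\cdot\nabla_jS'.$$
For $\Psi=e^S\prod_j(\sqrt\rho\,e^{iL\theta})(x_j)$ one has $(i\partial_t-H)\Psi=R(S)\Psi$, where
$$R(S)=iDS+\Delta^\rho S+\Gamma(S,S)-\sum_{j<k}V_\varepsilon(x_j-x_k)+\sum_j\Big(g\rho+\frac{\Delta\sqrt\rho}{\sqrt\rho}\Big)(x_j).\tag{3}$$
We shall make $R(S)$ constant on typical configurations, up to any power of $1/N$.

**Definition 2.1.** Let $\sigma=\sum_j\delta_{x_j}-n\,dx$. For a symmetric kernel $K$ of $k$ variables put
$$I_k(K)=\frac1{k!}\int K\,d\sigma^{\otimes k},$$
where no particle may be used twice. We call $k$ the *level*.

Both $D$ and $\Delta^\rho$ commute with $I_k$. The usual product rule [13] shows that $\Gamma(I_k(K),I_{k'}(K'))$ is a finite sum of terms $I_m$. Their kernels are obtained as follows:

- identify one or more variables of $K$ with variables of $K'$ (the *shared* variables);
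- form $\nabla_yK\cdot\nabla_yK'$ in one shared variable $y$;
- integrate any subset of the shared variables against $n$ (*contract* them), and symmetrize.

Exponents of this kind are the Jastrow–Feenberg functions of quantum fluids [11]. See [12] for a rigorous use of Jastrow factors in energy bounds. Correcting the microscopic structure in finitely many steps is also the strategy of [1], where the object corrected is a counting functional.

### 2.2 Derivation of the condensate dynamics

Let $\mu_1(\varrho)=\frac{32g}{3\sqrt\pi}(a\varrho)^{3/2}$. Define $(\rho_1,\theta_1)$ on $\mathbb T^3$ by
$$\partial_t\rho_1+\operatorname{div}(\rho_1v+2\rho\nabla\theta_1)=0,\qquad \partial_t\theta_1+v\cdot\nabla\theta_1+g\rho_1=-\mu_1(\rho),\tag{4}$$
with $\theta_1(0)=0$ and $g\rho_1(0)=\int\mu_1(\rho_0)-\mu_1(\rho_0)$.

**Theorem 2.2.** *Let $0<\kappa<2/3$. There is $\eta>0$ with the following property. For every $B<\infty$ and all large $N$ there are a symmetric normalized $\Psi_0\ge0$ and a number $E$ with*
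$$\|(H_0-E)\Psi_0\|\le N^{-B},\qquad E/N\to\int\big(A_0\rho_0+\tfrac g2\rho_0^2\big),$$
*such that the solution of (1) satisfies the following, uniformly in $0\le t\le T$.*

*(a) There are real functions $\vartheta_t$ with $\|\nabla\vartheta_t\|_\infty\le N^{o(1)}(\varepsilon+\hbar^2)$ such that*
$$\operatorname{Tr}\big|\gamma_t-|\varphi_t\rangle\langle\varphi_t|\big|\le N^{-\eta},\qquad\varphi_t=\sqrt{\rho_t}\,e^{i(\theta_t+\vartheta_t)/\hbar}.\tag{5}$$

*(b) If $\kappa<1/2$, then (5) holds with $\varphi_t$ replaced by the solution $\varphi^{GP}_t$ of (2) with initial value $\sqrt{\rho_0}$.*

*(c) If $\kappa\ge1/2$, then $\|\nabla\vartheta_t/\varepsilon-\nabla\theta_1(t)\|_\infty\le N^{-\eta}$. Whenever $\theta_1(t)$ is not constant,*
$$\limsup_{N\to\infty}\langle\varphi^{GP}_t,\gamma_t\varphi^{GP}_t\rangle<1.$$
*Such times exist unless $v\equiv0$ on $[0,T]$.*

**Remark 2.3.**

(a) The state $\Psi_0$ is constructed in the proof. An exact nonnegative eigenfunction would be the ground state, but we do not prove that $\Psi_0$ is close to the ground state. By unitarity, the limiting statements extend to all initial states at norm distance $o(1)$ from $\Psi_0$.

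(b) For $\kappa=1/2$ the condensate is $e^{i\theta_1}\varphi^{GP}$.

(c) Hard cores, regions of vacuum and times after the first shock are not covered.

### 2.3 Skeleton of the Proof

1. In Section 3 we bound kernels by products over spanning trees. Such bounds survive the product rule, and contracting a loop gains a factor $\varepsilon$.
2. In Section 4 we construct the correlations that cannot be treated perturbatively: those of close clusters, and the pair correlations on all scales.
3. In Section 5 we remove the remaining terms of $R(S)$ order by order. The linear solver loses only $N^{o(1)}$, which allows $L$ to be any power of $1/\varepsilon$.
4. In Section 6 we show that the resulting wave function lives on configurations where polynomials of high level are small. Unitarity then gives a norm approximation.
5. Sections 7 and 8 prove the Theorem.

## 3 Preliminaries

**Notation 3.1.** We write $P\lesssim Q$ for $|P|\le CQ$. Both $P\prec Q$ and $P=O(Q)$ mean $|P|\le N^{o(1)}Q$, uniformly in all variables and in $t\le LT$. Put
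$$\varepsilon_1=\varepsilon+L^{-2},\qquad\varepsilon_2=\varepsilon+L^{-1/2}.$$
For two variables $x,y$ we write $r=|x-y|$. A kernel may carry one additional *spectator* variable $z$, on which the operators do not act. The spectator counts as a variable in Definitions 3.2 and 3.4.

**Definition 3.2.** Let $w(x)=\varepsilon(\varepsilon+|x|)^{-1}(1+|x|)^{-2}$. For $X=(x_1,\dots,x_k)$ let $W(X)$ be the maximum over spanning trees of $\prod_{\text{edges}}w(x_i-x_j)$. Put
$$d_j=\min\big(1,\varepsilon+\min_{i\ne j}|x_i-x_j|\big),\qquad d=\min_jd_j,\qquad\ell=\min(1,\varepsilon+\operatorname{diam}X).$$
For one point all these equal $1$.

For two points we shall often use
$$\int n\,w/d^2\,dy\prec1,\qquad\int n\,w^2/d\,dy\prec\varepsilon.\tag{6}$$

**Lemma 3.3.**

*(a) For any ordering, $W(X)\asymp\prod_{j\ge2}w(\operatorname{dist}(x_j,\{x_1,\dots,x_{j-1}\}))$. If $Y\cap Y'\neq\emptyset$, then $W(Y)W(Y')\lesssim W(Y\cup Y')W(Y\cap Y')$.*

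*(b) Say that an operator in one variable has size $M$ if its kernel is bounded by a radially decreasing function with integral $O(M)$. Such an operator maps $O(W)$ to $O(MW)$.*

*(c) Let $p\in\{0,1,2\}$ and $q\in\{0,1\}$, with $q=0$ if there are fewer than three points. With $\lambda=\min(1,\varepsilon+\sqrt\tau)$,*
$$e^{\tau\Delta}(Wd^{-p}\ell^{-q})\prec W\lambda^{-p}\ell^{-q}.$$

*Proof.* (a) Join points at distance at most $b$, and let $c$ be the number of components. At least $c-1$ of the distances in the product exceed $b$, and at most $c-1$ exceed $kb$. The same holds for the edges of a minimal spanning tree. So the two ordered lists of lengths agree up to a factor $k$. For the second claim, list $Y\cap Y'$ first.

(b) By (a), $W(X)\asymp W(X\setminus x_k)\sum_{j<k}w(x_k-x_j)$. The Hardy–Littlewood maximal function of $w$ is $O(w)$.

(c) A minimal spanning tree contains a closest pair and an edge of length comparable to the diameter. So the function is bounded by a sum of tree products in which one edge carries the factor $d^{-p}$ and another the factor $d^{-q}$. Under the heat kernel, the joint density of the edge vectors is bounded by a constant times a product of wider Gaussians. This also holds with one vertex fixed. The Gaussian average of $wd^{-p}$ is $O(w\lambda^{-p})$, which gives the bound $W\lambda^{-p-q}$.

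This suffices if $\ell\lesssim\lambda$. Otherwise, displacements much smaller than $\ell$ do not change the order of $\ell$, and the larger ones gain a factor $\lambda/\ell$ from the Gaussian tail. ∎

The next definition will save us from estimating derivatives separately.

**Definition 3.4.** A vector field $\xi$, depending smoothly on $t/L$, has *scale* $b$ if $\nabla^m\xi\lesssim b^{1-m}$ for all $m\ge0$. For $\varepsilon\le b\le L$ let $\mathcal Z_b$ consist of $L\partial_t$, the $\varepsilon\nabla_j$, and all $\sum_j\xi(x_j)\cdot\nabla_j$ with $\xi$ of scale $b$ or $L$. A kernel $K$ is *regular* if $Z_1\cdots Z_mK\prec N^C$ for all $Z_i\in\mathcal Z_b$, uniformly in $b$, with $C$ independent of $m$.

**Lemma 3.5.**

*(a) Let $K$ be regular and $K\prec M$, where $M$ is a product of powers of $N,W,d,\ell$. Then $Z_1\cdots Z_mK\prec M$. In particular $DK\prec M/L$ and $\nabla_jK\prec M/d_j$. Derivatives in variables at distance at least $b$ from all others cost $1/b$ each.*

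*(b) Regularity is preserved by derivatives, products and contractions. It is preserved by operators with kernel $E(t/L,x/L;x-y)$, smooth in the first two arguments, if all derivatives weighted by the corresponding powers of $r$ have $L^1$ norm $O(N^C)$. It is also preserved by the inverse of $-\nabla\cdot F^2\nabla+\mathcal V$, if $F\asymp1$ and $1\lesssim\mathcal V\prec d^{-2}$ are regular.*

*Proof.* (a) The weight $M$ is bounded below by a power of $N$. It changes by a bounded factor along the flow of $Z$ for unit time. On flow lines apply
$$\|K'\|_\infty\lesssim\|K\|_\infty^{1-1/m}\big(\|K\|_\infty+\|K^{(m)}\|_\infty\big)^{1/m}$$
with $m$ arbitrarily large, and repeat. For the last claims take $\xi=Lv$, or take bump functions around the variables concerned.

(b) A field $\sum_j\xi(x_j)\cdot\nabla_j$ passes through an integral at the price of $\operatorname{div}\xi$. On functions of $x-y$ it acts like $r\nabla$, because $\xi$ is Lipschitz. For the inverse, commute the $Z_i$ through the equation. By (a) and Hardy's inequality, each commutator is a form bounded by $N^{o(1)}$ times the $H^1$ form. This gives $H^1$ bounds with an exponent independent of $m$. The fields $\varepsilon\nabla_j$ and Sobolev's inequality turn them into pointwise bounds. ∎

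All kernels constructed below are regular by this Lemma, unless we give a separate argument.

**Lemma 3.6.** *Consider a term of $\Gamma(I_k(K),I_{k'}(K'))$ on a level $m\ge1$.*

*(a) If $\nabla K\prec W$ and $\nabla K'\prec W/\ell$, the term is $O(W/d)$. Suppose that two or more variables are shared. Then it is $O(\varepsilon W/d)$ if one of them is contracted, or if $\nabla K'\prec W$.*

*(b) If both gradients are $O(W/\ell)$, uncontracted terms are $O(W/(d\ell))$. Contracted terms obey the bounds in (a), except that no factor $\varepsilon$ is gained when $k=k'=2$ and both variables are shared.*

*Each further contraction gains another $\varepsilon$ if at least two shared variables were left before it. Passing from level 1 to level 0 costs a factor $N$.*

*Proof.* Let $Y_0$ be the set of shared variables. By Lemma 3.3 (a), the product of the tree weights is $\lesssim W\cdot W(Y_0)$. If $|Y_0|\ge2$, then $W(Y_0)\lesssim\varepsilon/d$. The diameter of the union is at most the sum of the two diameters. This settles the uncontracted terms.

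Now contract $y\in Y_0$. The tree weights depend on $y$ through one factor $w$ of the distance from $y$ to the other variables, and through two such factors if $|Y_0|\ge2$. A factor $1/\ell$ is at most $C/d_y$. If its kernel has three or more variables, it is also at most $1/d$ of the remaining variables. Apply (6), and repeat for further contractions. ∎

Call a kernel *trivial* if it equals $\sum_jK'(X\setminus x_j)$ with $K'\prec\varepsilon L^{-3}W$ regular, or if it is a constant on level 1. We have $I_1(1)=0$ on $N$ particles, and
$$I_{m+1}\Big(\sum_jK'(X\setminus x_j)\Big)=I_1(1)I_m(K')-mI_m(K')-I_{m-1}\Big(\int nK'\Big).\tag{7}$$
So trivial kernels can be moved to lower levels with a gain $\varepsilon L^{-3}$.

## 4 Microscopic Structure

### 4.1 Close clusters

**Lemma 4.1.** *Let $F\asymp1$ be regular with $\nabla F\prec\varepsilon/d^2$. Put $b=2\nabla F/F$ and $\mathcal L=\Delta+b\cdot\nabla$. Let $K\prec Wd^{-p}\ell^{-q}$, with $p\in\{1,2\}$ and $q$ as in Lemma 3.3. Then $s=(1-\mathcal L)^{-1}K$ satisfies*
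$$s\prec W\ell^{-q},\qquad\nabla s\prec Wd^{1-p}\ell^{-q}.$$

*Proof.* Since $\mathcal L=F^{-2}\nabla\cdot F^2\nabla$, Aronson's Gaussian bound holds [14]: the kernel of $e^{\tau\mathcal L}$ is at most that of $Ce^{C\tau\Delta}$, with $C$ depending only on the dimension and on the upper and lower bounds of $F$. Lemma 3.3 (c) then gives the bound on $s$.

For $p=2$ use the interior gradient estimate on a ball of radius $N^{-o(1)}d$, chosen so that the drift is small on it. For $p=1$ let $s_0=(1-\Delta)^{-1}K$. The gradient of the free heat kernel costs $\tau^{-1/2}$, so $\nabla s_0\prec W\ell^{-q}$. Now $(1-\mathcal L)(s-s_0)=b\cdot\nabla s_0\prec\varepsilon Wd^{-2}\ell^{-q}$. Apply the case $p=2$ and use $\varepsilon\le d$. ∎

Let $\chi(r)$ be smooth, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Put $f_\varepsilon=f(\cdot/\varepsilon)$ and $s_2^0=\chi\log f_\varepsilon$.

**Lemma 4.2.** *There are real, symmetric, time independent kernels $s_k^0,e_k$ for $k\ge2$, bounded uniformly in $N$, with $s^0_k,e_k\prec W$ and $\nabla s_k^0\prec W/\ell$. The function $F_k=\exp\sum_{Y\subset X}s^0(Y)$ satisfies the hypotheses of Lemma 4.1, and*
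$$\Big(-\Delta+\sum_{i<j}V_\varepsilon(x_i-x_j)\Big)F_k=\sum_{Y\subset X}e(Y)\,F_k.$$

*Proof.* For $k=2$ this is the scattering equation. Let $k\ge3$ and assume the claim for fewer variables. Let $F_<$ be the product over proper subsets, and put $H'=-\Delta+\sum V_\varepsilon-\sum_{Y\ne X}e(Y)$. Then $H'F_<=-KF_<$, where
$$K=\sum_{Y\cup Y'=X,\ Y,Y'\ne X}\nabla s^0(Y)\cdot\nabla s^0(Y')\prec W/(d\ell).$$
For a large constant $M$ define $F_k=M(H'+M)^{-1}F_<$. The Brownian expectation of $\int_0^1V_\varepsilon\,d\tau$ is bounded uniformly in $N$. So the Feynman–Kac formula and Jensen's inequality give $F_k\asymp1$.

Put $s_k^0=\log(F_k/F_<)$ and $y=e^{-s_k^0}-1$. Then $e_k=My$ and
$$\big(M(1+y)-\mathcal L\big)y=-(1+y)K.$$
As $1+y\asymp1$, the maximum principle and the Gaussian bound give $y\prec W$. Hence $F_k-1\prec\varepsilon/d$ and $\Delta F_k\prec\varepsilon/d^3$, so that $\nabla F_k\prec\varepsilon/d^2$. Lemma 4.1 with $p=q=1$ now gives $\nabla y\prec W/\ell$. ∎

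### 4.2 The pair function

Sound waves of wavelength $L$ do not follow the background adiabatically. We treat them by the construction used for Hadamard states [15].

**Lemma 4.3.** *On $\mathbb T^3$ there is a smooth family $\mathfrak u_t$ of pseudodifferential operators with principal symbol $-\sqrt{g/2\rho}\,|k|^{-1}$ and symmetric kernel, real and constant for $t\le0$. The operator $-\operatorname{Re}\mathfrak u$ is positive definite on functions of mean zero. For some smooth $\alpha$,*
$$iD\mathfrak u+2\int\rho(z)\nabla_z\mathfrak u(x,z)\cdot\nabla_z\mathfrak u(z,y)\,dz=g\delta(x-y)+\alpha(x)+\alpha(y).$$

*Proof.* Let $P=-\nabla\cdot\rho\nabla$ and $\mathfrak u_0=-\sqrt{g/2}\,P^{-1/2}$. Solve (4) with right hand side zero and data $\theta_1=-i\mathfrak u_0\rho_1$. Here $\rho_1$ has mean zero and $\theta_1$ is taken modulo constants. The form $\int(\rho_1\theta_1'-\rho_1'\theta_1)$ is conserved. So $\operatorname{Im}\int\bar\rho_1\theta_1$ stays positive, and $\rho_1(0)\mapsto\rho_1(t)$ is injective.

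Solve $iD\tilde{\mathfrak u}+2\tilde{\mathfrak u}P\tilde{\mathfrak u}=g$ modulo smoothing operators, order by order in the symbol, with $\tilde{\mathfrak u}_0=\mathfrak u_0$. For $\zeta=\theta_1+i\tilde{\mathfrak u}\rho_1$ we get $\zeta(0)=0$ and
$$D\zeta=2i\tilde{\mathfrak u}P\zeta+(\text{smoothing})\rho_1,\qquad\partial_t\rho_1+\operatorname{div}(\rho_1v)=-2iP\tilde{\mathfrak u}\rho_1+2P\zeta.$$
Both equations are first order hyperbolic. So $\rho_1(0)\mapsto\zeta(t)$ is smoothing, and $\rho_1(0)\mapsto\rho_1(t)$ is an isomorphism of every Sobolev space plus a smoothing operator. Being injective, it is invertible.

Thus $\theta_1=-i\mathfrak u_t\rho_1$ with $\mathfrak u-\tilde{\mathfrak u}$ smoothing. The conserved form gives symmetry and positivity. Differentiating gives the stated equation on functions of mean zero. ∎

For a constant density $\varrho$ define the Fourier multipliers
$$\omega_\varrho=\sqrt{k^4+2g\varrho k^2},\qquad 1+2U_\varrho=\omega_\varrho/k^2,\qquad\text{so that}\quad U_\varrho+U_\varrho^2=U^0_\varrho:=\frac{g\varrho}{2k^2}.\tag{8}$$
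For a multiplier $M_\varrho$ let $[M]$ be the mean of its two convolution kernels at $\varrho=\rho(x)$ and $\varrho=\rho(y)$, with $k=0$ omitted. Kernel bounds for multipliers follow by dyadic decomposition. For instance $\nabla^m[U]\prec r^{-1-m}(1+r)^{-1}$.

Let $m_\varepsilon=V_\varepsilon f_\varepsilon/(g\varepsilon)$. This is a probability density, and $1-f_\varepsilon=m_\varepsilon*(a\varepsilon/r)$. Put
$$u_\infty=\varepsilon L^{-2}\mathfrak u_{t/L}(x/L,y/L),\qquad u'=u_\infty+\varepsilon\big[\sqrt{g/2\varrho}\,|k|^{-1}\big].$$
The kernel $u'$ comes from an operator of order $-2$, so $\nabla^mu'\prec\varepsilon L^{-1}r^{-1-m}$. Our pair function is
$$u=u^{\rm c}+u^{\rm B}+(1-\chi)u',\qquad u^{\rm c}=\chi\,(\log f_\varepsilon+1-f_\varepsilon),\qquad u^{\rm B}=-\varepsilon\,[\varrho^{-1}U\hat m_\varepsilon].$$
It defines the one particle operators
$$\omega s=-\Delta^\rho s-2\int n(z)\nabla_zu(\cdot,z)\cdot\nabla s(z)\,dz,\qquad\mathcal Us=-\int n(z)\operatorname{Re}u(\cdot,z)\,s(z)\,dz.$$
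Let $\omega^\sharp=(1+2\mathcal U)(-\Delta^\rho)$, which is $\omega$ with $u$ replaced by $\operatorname{Re}u$.

**Lemma 4.4.**

*(a) $\nabla(u-s_2^0)\prec\varepsilon(1+r)^{-3}$ and $\int n|u-u_\infty|\,dy\prec1$.*

*(b) Up to a trivial kernel,*
$$iDu+\Delta^\rho u+(\nabla_xu)^2+(\nabla_yu)^2+2\int n\nabla_zu(x,z)\cdot\nabla_zu(z,y)\,dz-V_\varepsilon\prec\varepsilon_2w/d.$$

*(c) Both $\omega$ and $\omega^\sharp$ equal $\omega_{\rho(x)}+E+E'\nabla$, with $E$ of size $1/L$ and $E'$ of size $\varepsilon_2$.*

*(d) The operator $1+2\mathcal U$ is positive definite on functions of mean zero in $L^2(n\,dx)$.*

*Proof.* (a) By (8), the $1/r$ singularity of $u^{\rm B}$ cancels that of $\chi(1-f_\varepsilon)$. What remains comes from $U^2$ and has gradient $O(\varepsilon)$. For $r\ge2$, the difference $u-u_\infty$ is $\varepsilon$ times a multiplier of order zero, so
$$\nabla^m(u-u_\infty)\prec\varepsilon r^{-3-m}.\tag{9}$$
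For $r\le2$ it is $O(\varepsilon r^{-2})$.

(b) Let $r\le\sqrt L$. The following are $O((1+r)w/(Ld))$: the terms with $u'$, the term $Du$, the terms in which $\rho$ is differentiated, and the errors from freezing $\rho$ at $x$. For frozen $\rho$, the scattering equation and (8) give
$$2\Delta u^{\rm c}+2|\nabla s_2^0|^2=V_\varepsilon-V_\varepsilon f_\varepsilon+O(\varepsilon w),$$
$$2\Delta u^{\rm B}+2\int n\nabla u^{\rm B}\cdot\nabla u^{\rm B}=V_\varepsilon f_\varepsilon+O(\varepsilon w/d+\varepsilon L^{-3}).$$
In the second line the errors come from $\hat m_\varepsilon^2-\hat m_\varepsilon$ and from $k=0$. The rest is $O(\varepsilon w/d)$, by (a) and $\nabla u^{\rm c}\lesssim\varepsilon^2/d^3$.

Let $r\ge\sqrt L$. Replace $u$ by $u_\infty$ in $Du$ and in the integral, integrating by parts where $z$ is near $x$ or $y$. By (a) and (9) the error is $O(\varepsilon r^{-4})$, and so are the other terms. Now use Lemma 4.3 and $\varepsilon r^{-4}\lesssim L^{-1/2}w$.

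(c) The kernel $n\nabla u^{\rm c}$ has size $\varepsilon$. In the other parts of $u$ integrate by parts. The term with $u'$ and the errors from freezing $\rho$ are $O(L^{-1}r^{-2}(1+r)^{-1})$. The frozen multiplier is $(\omega_\varrho-k^2)\hat m_\varepsilon$. Finally, $\hat m_\varepsilon-1$ is an operator of size $\varepsilon$ composed with $\nabla$.

(d) Write the form in terms of the density $\rho s$. By Lemma 4.3, the contribution of $u_\infty$ is at least that of $c(1-\Delta)^{-1/2}$. So up to an operator of norm $o(1)$, the form is bounded below by the one with symbol
$$\varrho^{-1}\big(1+2U_\varrho-\sqrt{2g\varrho}/|k|\big)+c(1+k^2)^{-1/2}\ge c'>0.$$
Its kernel is $O(r^{-2}(1+r)^{-2})$ off the diagonal. Localize to cubes of side $\sqrt L$ and freeze $\rho$ in each. ∎

## 5 Iterative Adjustment of the Exponent

### 5.1 The linearized equation

On level $k$ let $b=2\nabla\log F_k$ and
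$$\mathcal D=iD-\sum_j\omega_j+b\cdot\nabla,\qquad\mathcal D^\sharp=-\sum_j\omega_j^\sharp+b\cdot\nabla.$$
In the *dynamic case* (the operator $\mathcal D$) all kernels are real and time independent for $t\le0$, and our constructions preserve this. In the *static case* (the operator $\mathcal D^\sharp$) time is a parameter and a spectator is allowed.

**Lemma 5.1.** *Let $K\prec W$ be regular. There is a regular $s$ with $s\prec LW$ and $\nabla s\prec W$ such that, up to a trivial kernel,*
$$\Big(iD-\sum_j\omega_j\Big)s=K+O(\varepsilon_2W).$$
*The same holds for $-\sum_j\omega_j^\sharp$. For two variables one also has $\nabla s\prec\varepsilon$.*

*Proof.* Fix a small $\eta>0$ and put $\tau_0=L^{1-\eta}$. Let $E_\tau$ be the operator whose kernel is that of $e^{-\tau\omega_\varrho}$ at $\varrho=\rho(x)$. With $\lambda_\tau=\max(\sqrt\tau,\tau)$, the $m$-th derivatives of this kernel are $O((r+\lambda_\tau)^{-3-m})$. So $E_\tau$ has size $1+|\log\tau|$, and $\nabla E_\tau$ has size $1/\lambda_\tau$.

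Up to the same logarithm, $(\partial_\tau+\omega)E_\tau$ maps $O(W)$ to $O((L^{-1}+\varepsilon_2/\lambda_\tau)W)$. Indeed, apart from the errors in Lemma 4.4 (c), there are only derivatives of $\rho$ and the mismatch between $\rho(x)$ and $\rho(z)$ in the nonlocal part of $\omega_\varrho$. That part has kernel $O(r^{-1}(1+r)^{-3})$.

Put $s=-\int_0^{\tau_0}E_\tau^{\otimes k}K\,d\tau$. Then $s\prec\tau_0W$ and $\nabla s\prec W$. For two variables, $E_\tau w\prec\varepsilon/(\varepsilon+\lambda_\tau)$ gives $\nabla s\prec\varepsilon$. By Lemma 3.5, $Ds\prec L^{-\eta}W$. Therefore
$$\Big(iD-\sum\omega_j\Big)s=K-E_{\tau_0}^{\otimes k}K+O\big((L^{-\eta}+\varepsilon_2)W\big).$$
Repeat this finitely many times with the last term as source, until that term is $O(\varepsilon_2W)$.

There remains a source $q=E_{\tau_0}^{\otimes k}\tilde K$ with $\tilde K\prec W$. Let $W_0$ be the minimum of $W$, which is of order $\varepsilon L^{-3}$ per edge. In the variables $t/L,x/L$, the $m$-th derivatives of $q$ are $O(L^{C_m\eta}W_0)$. We solve for $q$ exactly, with $u$ replaced by $u_\infty$ and the term $-\Delta^\rho$ of $\omega$ dropped.

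- In the static case the one particle operator is $-2L^{-1}(\operatorname{Re}\mathfrak u)P$. Modulo constants, it is similar to a positive elliptic operator of order one. So the sum over $j$ is invertible on smooth functions, modulo trivial kernels.
- In the dynamic case take the static solution for $t\le0$. Subtract its trivial remainder from $q$, and continue with the propagator of $iD+2L^{-1}\sum_j(\mathfrak uP)_j$. This propagator is bounded on all Sobolev spaces of $\mathbb T^{3k}$ for $t\le LT$.

The $m$-th macroscopic derivatives of the solution are $O(L^{1+C_m\eta}W_0)$. So its gradient is $O(L^{C\eta}W_0)$. Restoring $\omega$ causes the error $-\Delta^\rho s+2\int n(u-u_\infty)\Delta^\rho s$ in each variable. This is $O(L^{C\eta-1}W_0)$ by Lemma 4.4 (a).

We have obtained all the claims, including regularity, with additional factors $L^{C_m\eta}$, where $C_m$ does not depend on $\eta$. Now let $\eta\to0$ sufficiently slowly as $N\to\infty$. ∎

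**Lemma 5.2.** *Let $K\prec W/d$ be regular. There is a regular $s$ with $s\prec LW$ and $\nabla s\prec W$ such that $\mathcal Ds=K+O(\varepsilon_2W/d)$, up to a trivial kernel. The same holds for $\mathcal D^\sharp$.*

*Proof.* The operator $\mathcal D-\mathcal L$ consists of $iD$, the terms $\nabla\log\rho\cdot\nabla$, and the integrals in the $\omega_j$.

Let $s'=(\mathcal L-1)^{-1}K$. By Lemma 4.1, $s',\nabla s'\prec W$, and so $\mathcal Ds'-K\prec W$. Remove this error by a kernel $s''$ from Lemma 5.1. That leaves $b\cdot\nabla s''\prec\varepsilon W/d^2$.

Put $s'''=(1-\mathcal L)^{-1}(b\cdot\nabla s'')$. Then $s'''\prec\varepsilon W$ and $\nabla s'''\prec\varepsilon W/d$. By (6), the error $s'''+(\mathcal D-\mathcal L)s'''$ is $O(\varepsilon W/d)$. Take $s=s'+s''+s'''$. ∎

### 5.2 The iteration

Fix a large $k_0$. A *remainder* is a finite sum
$$\sum_{k\ge1}I_k(R_k)+I_1(1)\sum_{k\ge0}I_k(K_k')$$
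with regular kernels, where $R_k\prec N^{-k_0}W$ for $k\le k_0$, $R_k\prec\varepsilon^{-2}W$ for $k>k_0$, and $K'_k\prec\varepsilon L^{-3}W$ for $k\ge1$.

**Proposition 5.3.** *There is*
$$S=I_1(s_1)+I_2(u+s_2)+\sum_{k=3}^{k_0}I_k(s_k^0+s_k),\qquad\nabla s_1\prec\varepsilon_1,\quad\nabla s_2\prec\varepsilon_2W,\quad\nabla s_k\prec W,$$
*real and time independent for $t\le0$, such that $R(S)=c(t)+{}$remainder. Here $c(t)=\frac g2\int n\rho+O(N\varepsilon_1)$.*

*Proof.* Start with all $s_k=0$, and always move trivial kernels by (7). The kernels of $R(S)$ then satisfy
$$R_1\prec\varepsilon_1,\qquad R_2\prec\varepsilon_2W/d,\qquad R_k\prec W/d\quad(3\le k\le k_0),\qquad R_k\prec W/d^2\quad(k>k_0).$$
Indeed, on the levels $3,\dots,k_0$ the uncontracted products of the $s^0$ cancel $\Delta s_k^0$ up to $e_k$. On level 2 we use Lemma 4.4 (b). On level 1 the exceptional term of Lemma 3.6 (b) combines with $g\rho-V_\varepsilon*n$ to $O(\varepsilon)$, because
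$$\int\big(V_\varepsilon-2|\nabla\log f_\varepsilon|^2\big)=g\varepsilon.\tag{10}$$
The same identity gives $c(t)$. All other terms are covered by Lemmas 3.5, 3.6 and 4.4 (a).

Suppose $R_k\prec MW/d$ for all $k\le k_0$. For $k=1,\dots,k_0$ in turn, apply Lemma 5.2 to $-R_k$ and add the resulting $I_k(s)$ to $S$. This creates products of $s$ with the kernels of $S$. Those on levels above $k$ are $O(MW/d)$. For the others there are four possibilities.

- The other factor is on level 1. This gains $\varepsilon_1$.
- The other factor is on level 2, and exactly one variable is shared and contracted. The part $u$ belongs to $\mathcal D$, and the part $s_2$ gains $\varepsilon_2$.
- The other factor has at least two variables, all shared and none contracted. The parts $s^0$ give $b\cdot\nabla$, which belongs to $\mathcal D$. The rest gains $\varepsilon$.
- At least two variables are shared and at least one is contracted. This gains $\varepsilon$.

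So one sweep replaces $M$ by $\varepsilon_2M$. The list also shows that levels 0, 1 and 2 never receive more than $O(N\varepsilon_1)$, $O(\varepsilon_1)$ and $O(\varepsilon_2W/d)$ respectively. Finitely many sweeps prove the claim. ∎

Let $\mathcal G=\Delta^\rho+2\Gamma(\operatorname{Re}S,\cdot)$.

**Corollary 5.4.** *Let $Q=\sum_{k\ge1}I_k(K_k(z,\cdot))$ be a finite sum with regular $K_k\prec W/d$. Then*
$$Q=q(z)+\mathcal G\sum_kI_k(p_k(z,\cdot))+\text{remainder},$$
*where $q\prec\varepsilon_1$ is regular, $p_k\prec LW$, and $\nabla_Xp_k\prec W$. Without a spectator one has $q\prec N\varepsilon_1$, and $q\prec N\varepsilon_1^2$ if $K_1=K_2=0$.*

*Proof.* Run the same iteration with $\mathcal D^\sharp$. Every step to a lower level gains $\varepsilon_1$. A step from a level $k\ge3$ directly to level 0 gains $\varepsilon^2$, by Lemma 3.6. ∎

## 6 Control of Typical Configurations

### 6.1 Polynomials on the good set

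Put
$$h=\varepsilon_2^{1/200},\qquad r_0\asymp\varepsilon^{1/6},\qquad r_1=\varepsilon^{1/3}h^2,\qquad r_2=\varepsilon^{1/12},\qquad r_3=\varepsilon^{2/3}.$$
Divide $\Lambda$ into cubic cells $c$ of side $r_0$. Let $N_c$ be the number of particles in $c$, and let $n_c=\int_cn\asymp\varepsilon^{-1/2}$. Let $\nu$ be the step function with values $\nu_c=N_c/n_c-1$. On other functions, an index $c$ denotes the average over $c$ with weight $n$.

**Definition 6.1.** For a large integer $J$, let $G$ be the set of configurations with these properties:

- (G1) $|\nu_c|\le h$ for all cells;
- (G2) every ball of radius $r_1$ contains at most $J$ particles;
- (G3) in each cell at most $h^2n_c$ particles have a neighbour within distance $r_1$.

Define $G'$ in the same way, with radius $3r_1$ and with the bounds $h/2$, $J/2$ and $h^2n_c/2$.

The next two Lemmas hold on $G$. They also hold with $2h$ in (G1), and after adding or removing boundedly many particles.

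**Lemma 6.2.** *Let $Y$ be nonempty and let $Z$ consist of $m$ variables. Then $\int W(Y,Z)\,d|\sigma|^{\otimes m}\prec W(Y)$.*

*Suppose also that $\operatorname{diam}Y\lesssim r_3$ and that no particle is within $r_3$ of $Y$. Then for regular $K\prec W$,*
$$I_m(K(Y,\cdot))\prec W(Y)\min\big(h^{\min(m,2)},h^{m/(J+1)}\big).$$
*If $Y$ is one point with no particle within $r_1$, it suffices that $K\prec W/\ell$.*

*Proof.* By (G1) and (G2), $\int w(x-z)\,d|\sigma|(z)\prec1$ for every $x$. This proves the first claim. Leave out the particles within $r_3$ of $x$. Then the integral is $O(h^2)$ on each of the following sets:

(i) $|x-z|\le3r_2$, where it is $\lesssim\varepsilon^{1/3}+h^{-6}r_2^2$;

(ii) the set of $z$ within $r_3$ of another particle, by (G3) and (i).

If no particle is within $r_1$ of $x$, these bounds also hold for $w/d$.

By a smooth partition of unity on the scale $r_2$, each variable of $Z$ is either separated from all other variables by $r_2$, or within $2r_2$ of one of them. On each cell,
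$$\int_c\phi\,d\sigma\lesssim n_c\big(h\sup|\phi|+r_0\sup|\nabla\phi|\big).$$
Apply this to all separated variables, using Lemma 3.5 for the mixed derivatives. Each of them gains $h+r_0/r_2\lesssim h$.

The other variables are estimated with $|\sigma|$. They lie in clusters of two or more points, where clusters are the connected components of $Y\cup Z$ at range $3r_2$. Order $Z$ so that each point is the closest one to $Y$ and its predecessors, and integrate in reverse order. Call a variable idle if it is a particle within $r_3$ of an earlier variable.

A variable that is neither idle nor first in its cluster gains $h^2$, by (i). If the second variable of a cluster disjoint from $Y$ is idle, the first gains $h^2$, by (ii). The first variable after $Y$ is not idle. By (G2), at most $J$ idle variables follow each other. So a cluster with $m'\ge1$ variables from $Z$ gains at least $\max(1,m'/(2J+2))$ factors $h^2$. ∎

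For an arbitrary point $z$, let $Y$ run through the subsets of its component at range $r_3$, and remove that component from the configuration. It has at most $J+1$ points. Lemma 6.2 then shows:
$$\text{for given }J,B\text{ and large }k_0,\text{ every remainder is }O(N^{-B})\text{ on }G.\tag{11}$$

Let $S_z(X)=S(X\cup z)-S(X)$. It is obtained from $S$ by fixing one variable of each kernel at $z$. Let $S_c$ be its average over $z\in c$.

**Lemma 6.3.**

*(a) For $z\in c$ we have $S_z-S_c\lesssim1$. If no particle is within $r_3$ of $z$, then $S_z-S_c\prec h$. The average of $|S_z-S_c|^2$ over $c$ is $O(r_0^2)$.*

*(b) The values of $\operatorname{Re}S_c+(\mathcal U\nu)_c$ in adjacent cells differ by $O(r_0h^2)$.*

*Proof.* (a) The kernels $s_k$ and $u-s_2^0$ have gradient $O(W)$, so they contribute an oscillation $O(r_0)$. For the $s^0_k$, the terms that involve only the component of $z$ are bounded by a constant. The others are $O(h)$, by Lemma 6.2. Moreover
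$$\nabla_zS_z\prec1+\sum_{|x_j-z|\le r_1}\varepsilon(\varepsilon+|x_j-z|)^{-2}.\tag{12}$$
The mean square of this over a cell is $O(1)$. Now use Poincaré's inequality.

(b) It suffices to show that $|\nabla_z(\operatorname{Re}S_z+\mathcal U\nu)|$ has cell average $O(h^2)$. The points $z$ within $r_1$ of a particle contribute $O(h^6+r_1)$, by (12). For the other $z$, the kernels with three or more variables give $O(h^2)$, by Lemma 6.2. The kernels $s_1$ and $s_2$ give $O(\varepsilon_2)$.

There remains $\int\nabla_z\operatorname{Re}u(z,y)\,(d\sigma-\nu n\,dy)$. This measure has mass zero in each cell, and $\nabla^2u\prec w/d^2$. So distant cells give $O(r_0)$. Neighbouring cells give $O(r_0)$ after averaging over $z$. ∎

### 6.2 The boundary of the good set is improbable

Let $\mathbb P$ be the probability measure proportional to $1_G\,e^{2\operatorname{Re}S}\prod_j\rho(x_j)$.

**Proposition 6.4.** *For given $B$ and large $J$ one has $\mathbb P(G')\ge1-N^{-B}$ for large $N$. The choice of $J$ does not depend on $k_0$.*

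*Proof.* *Step 1: short distances.* Condition on the cell of every particle. Moving a particle within its cell, to a point farther than $2r_1$ from all others, preserves $G$. Such points fill most of the cell. By Lemma 6.3 (a), the conditional joint density of any $m$ particles is therefore at most
$$(Cr_0^{-3})^m.\tag{13}$$
Since $nr_1^3\asymp h^6$, the stronger form of (G2) fails with probability $\lesssim Nh^{3J-6}$.

If the stronger form of (G3) fails in a cell, there are $\gtrsim(h^2n_c)^m$ choices of $m$ disjoint close pairs there. The expected number of such choices is $\lesssim(h^6n_c)^m$. Take $m$ large. These bounds hold for all occupation numbers with $|\nu|\le2h$.

*Step 2: the free energy of the occupation numbers.* Let $e^{-\mathcal F}$ be the total weight of the configurations with given $(N_c)$ that satisfy (G2) and (G3). Move one particle from $c$ to an adjacent cell $c'$. By Step 1 we may assume that the other particles satisfy the stronger conditions, so that the moved particle is unconstrained. By Lemma 6.3 (a), its integral over $c$ is $n_ce^{2\operatorname{Re}S_c}(1+O(r_0^2))$, up to a common factor. By Lemma 6.3 (b),
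$$\mathcal F=\sum_cn_c\,\Xi(\nu_c)+\int n\,\nu\,\mathcal U\nu+\mathcal E,\qquad\Xi'(\nu)=\log(1+\nu),$$
where $\mathcal E$ changes by $O(r_0h^2)$ under each such move.

Two vectors satisfying (G1) can be joined by a shortest sequence of moves along which $|\nu|\le2h$. For this, carry the particles one at a time from cells with a surplus to cells with a deficit. So $\mathcal E$ is Lipschitz for the distance that counts moves.

Extend $\mathcal E$ with the same Lipschitz constant to all integer vectors of sum $N$ (McShane's extension). Extend $\Xi$ so that $\Xi'(\nu)-\nu\lesssim h^2$ and $\Xi''\lesssim1$. By Lemma 4.4 (d), $e^{-\mathcal F}$ is summable and defines a probability $\tilde{\mathbb P}$. Conditioned on (G1), this is the law of $(N_c)$ under $\mathbb P$. So it suffices to show that $\|\nu\|_\infty\le h/2$ with high probability under $\tilde{\mathbb P}$.

*Step 3: an approximate inverse of $1+2\mathcal U$.* Let $z$ be the centre of a cell. Let $K\prec w/d^2$ be a bump of radius $\varepsilon$ at $z$ with $\int nK=1$. Apply Lemma 4.1 with $p=2$ and then Lemma 5.2, with $z$ as spectator. This gives $s$ with $\nabla s\prec w/d$ and
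$$\omega^\sharp s=K+O(\varepsilon_2w/d)+\text{const}.$$
Put $p=-\Delta^\rho s$. By Lemma 3.5, $p\prec w/d^2$, and so $\int n|p|\prec1$. Since $\int n\nu=0$ and $\nabla\mathcal U\nu\prec\|\nu\|_\infty$,
$$l_z(\nu):=\sum_cn_cp_c\,(\nu+2\mathcal U\nu)_c=\nu(z)+O(h^2)\|\nu\|_\infty.\tag{14}$$

*Step 4: a random shift.* Let $\lambda=\pm\varepsilon^{-1/4}$. We have $np=-\operatorname{div}(n\nabla s)$ with $\int n|\nabla s|\prec1$. Hence the vector $(\lambda n_cp_c)$ is a combination of single moves, with nonnegative coefficients of sum $O(|\lambda|/r_0)$. Replace the coefficients by independent Poisson variables with these means. This gives a random integer vector $k$.

For each value of $k$, the quantity $e^{\mathcal F-\mathcal F(\cdot-k)}$ has expectation one under $\tilde{\mathbb P}$. The average of its exponent over $k$ is $\lambda l_z(\nu)$, up to three errors:

- $O(|\lambda|h^2)$ from $\mathcal E$ and from $\Xi'-\nu$;
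- $O(\lambda^2\varepsilon^{1/2})$ from the second order terms in the mean of $k$;
- $O(|\lambda|\varepsilon^{1/2}/r_0)$ from the variance of $k$.

By Jensen's inequality, $e^{\lambda l_z(\nu)}$ has expectation at most $e^{O(|\lambda|h^2)}$. So $|l_z(\nu)|>h/4$ has probability at most $e^{-|\lambda|h/8}$. Take the union over $z$ and use (14). ∎

### 6.3 Norm approximation

There is a smooth symmetric cutoff $0\le\zeta_t\le1$, supported in $G$ and equal to $1$ on $G'$. Its derivatives up to second order are bounded by a fixed power of $N$. To obtain it, multiply the indicator of (G2) and (G3) at radius $2r_1$ by smooth cutoffs in the $\nu_c$, and mollify each coordinate on the scale $\varepsilon$. Such displacements change $N_c$ by $\lesssim Jr_0^2/r_1^2\ll hn_c$. Put
$$\tilde\Psi_t=C\,\zeta_t\,e^{S+i\int_0^tc}\prod_j(\sqrt\rho\,e^{iL\theta})(x_j),\qquad\Psi_0=\tilde\Psi_0,\qquad\|\Psi_0\|=1.$$

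**Corollary 6.5.** *Given $B$, choose first $J$ and then $k_0$ large. Then $\|\Psi_t-\tilde\Psi_t\|\le N^{-B}$ for $0\le t\le LT$, and $\Psi_0$ has the properties stated in the Theorem.*

*Proof.* By (11) and Proposition 6.4, $\|(i\partial_t-H)\tilde\Psi_t\|\le N^{-B'}\|\tilde\Psi_t\|$, with $B'$ as large as we wish. Duhamel's formula gives the first claim. At $t=0$ the same inequality is the approximate eigenvalue equation, with $E=\mu N-c(0)$. ∎

From now on $\mathbb E$ is the expectation for the normalized density $|\tilde\Psi_t|^2$. We omit errors that are arbitrarily high powers of $1/N$. Up to such errors, $\mathbb E$ agrees with the expectation under $\mathbb P$, and our polynomials satisfy
$$\mathbb E[Q\,\mathcal GQ']=-\mathbb E\,\Gamma(Q,Q').\tag{15}$$

## 7 Condensation, and Proof of the Theorem for $\kappa<1/2$

Let $\bar S(z)=\mathbb ES_z$, and define $\vartheta$ by $L\vartheta=\operatorname{Im}\bar S$. Apply Corollary 5.4 to $\nabla_zS_z-\nabla s_1(z)$. This gives
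$$\nabla_zS_z=\nabla\bar S(z)+\mathcal GQ_z,\qquad\nabla\bar S\prec\varepsilon_1,\qquad\nabla_jQ_z\prec w(z-x_j).\tag{16}$$
In particular $\nabla\vartheta$ obeys the bound in part (a). Let $S_\Lambda$ be the average of $S_z$ over $\Lambda$.

**Lemma 7.1.** *For every cell, the variance of $S_c-S_\Lambda$ is $O(\varepsilon^{2/3})$.*

*Proof.* With the Green function of $\Lambda$ we can write $S_c-S_\Lambda=\int\xi(z)\cdot\nabla_zS_z\,dz$. Here $\xi\lesssim(r_0+|z-z_c|)^{-2}$, and $z_c$ is the centre of $c$. Put $Q=\int\xi\cdot Q_z\,dz$. By (16) and Lemmas 3.5 and 6.2,
$$\nabla_jQ\prec\varepsilon(1+|x_j-z_c|)^{-2},\qquad\nabla_j(S_c-S_\Lambda)\prec\varepsilon(r_0+|x_j-z_c|)^{-2}/d_j,$$
where $d_j$ refers to the whole configuration. By (13), the conditional expectation of $1/d_j$ is $O(\varepsilon^{-1/3})$. By (15) and (16), the variance is bounded by
$$N^{o(1)}\varepsilon^{5/3}\int n\,(1+|x|)^{-2}(r_0+|x|)^{-2}\,dx\prec\varepsilon^{2/3}.\qquad∎$$

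*Proof of part (a).* Write $X=(x_1,X')$. With both factors normalized, let
$$\Theta(x,x_1,X')=\varphi_t(x)\tilde\Psi_t(x_1,X'),$$
and let $\Theta'$ be $\Theta$ with $x$ and $x_1$ exchanged. Then $\langle\Theta,\Theta'\rangle=\langle\varphi_t,\gamma_t\varphi_t\rangle$. We show that $\Theta'$ is close to $\Theta$.

Under $|\Theta|^2$, the following hold with probability $1-O(h)$.

- Both cutoffs $\zeta$ equal one, and no particle of $X'$ is within $r_3$ of $x$ or $x_1$.
- In the cells of $x$ and of $x_1$, the quantity $S_c(X)-S_\Lambda(X)$ is within $h$ of its mean. For $x$ this is Lemma 7.1. For $x_1$ use also symmetry and (G1).

Replacing $X$ by $X'$ changes $\nabla_zS_z$ by $O(w/d)$, evaluated at $(z,x_1)$. So it changes $S_c-S_\Lambda$ by $O(\varepsilon/r_0)$. By Lemma 6.3 (a) and the choice of $\vartheta$, we get
$$\Theta'=m\,\Theta\,e^{O(h)},\qquad m=\exp\operatorname{Re}\big(\bar S(z_c)-\bar S(z_{c_1})\big)>0,$$
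where $c\ni x$ and $c_1\ni x_1$. The set $\Omega$ on which this relation holds is invariant under the exchange. It therefore has probability $1-O(h)$ under $|\Theta'|^2$ as well.

Let $\alpha$ and $\alpha'$ be the sequences of norms of $1_\Omega\Theta$ and $1_\Omega\Theta'$, restricted to the pairs of cells $(c,c_1)$. Then $\|\alpha'-m\alpha\|_2\prec h$. By (G1), both sequences are within $O(\sqrt h)$ of $\sqrt{n_cn_{c_1}}/N$. Hence
$$\|1_\Omega(m-1)\Theta\|=\|(m-1)\alpha\|_2\prec\sqrt h.$$
It follows that $\|\Theta-\Theta'\|\prec\sqrt h$, and so $1-\langle\varphi_t,\gamma_t\varphi_t\rangle\prec h$. This implies (5). ∎

*Proof of part (b).* For $\kappa<1/2$ the oscillation of $\vartheta/\hbar$ is $O(N^{2\kappa-1}+\hbar)$. It remains to compare $\varphi^{GP}$ with $\sqrt\rho\,e^{i\theta/\hbar}$, which is standard [16].

On $\mathbb T^3$, their quotient $\psi$ satisfies
$$i\hbar D\psi+\hbar^2\Delta^\rho\psi=\big(g\rho(|\psi|^2-1)-\hbar^2\Delta\sqrt\rho/\sqrt\rho\big)\psi.$$
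The energy $e=\int\hbar^2\rho|\nabla\psi|^2+\frac g2\rho^2(|\psi|^2-1)^2$ vanishes initially, and $\dot e\le Ce+C\hbar^2\sqrt e$. So $\|\nabla\psi\|_2\lesssim\hbar$, and $\psi$ is within $C\hbar$ of a constant in $L^2$. ∎

## 8 The Phase for $\kappa\ge1/2$

Now $L\ge1/\varepsilon$, so $\varepsilon_1\le2\varepsilon$. For regular $K\prec W/d$, Corollary 5.4 gives
$$\mathbb EI_k(K)\prec N\varepsilon\quad(k=1,2),\qquad\mathbb EI_k(K)\prec N\varepsilon^2\quad(k\ge3).\tag{17}$$
We need the leading term on level 2. Let $\mathfrak p=-\varepsilon\,[\varrho^{-1}2U\hat m_\varepsilon/(1+2U)]$, which is $O(w)$.

**Lemma 8.1.** *For regular $K\prec w$,*
$$\mathbb EI_2(K)=\tfrac12\iint n(x)n(y)\,\mathfrak p\,K+O(N\varepsilon\varepsilon_2).$$

*Proof.* By Lemma 5.1 there is $s$ with $\nabla s\prec\varepsilon(1+r)^{-3}$ and $(\omega_x^\sharp+\omega_y^\sharp)s=K+O(\varepsilon_2w)$, up to a trivial kernel. Expand $\mathbb E\,\mathcal GI_2(s)=0$ by Lemma 3.6. Using (17) and $b\cdot\nabla s\prec\varepsilon w/d$, we get
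$$\mathbb EI_2(K)=2\iint n(x)n(y)\nabla_x\operatorname{Re}u\cdot\nabla_xs+O(N\varepsilon\varepsilon_2).$$
Freezing $\rho$ as in Lemma 4.4 gives
$$\nabla_x\big((1+2\mathcal U_x)\mathfrak p-2\operatorname{Re}u\big)\prec\varepsilon w/d^2+(1+r)w/(Ld).$$
So $2\operatorname{Re}u$ may be replaced by $(1+2\mathcal U_x)\mathfrak p$. Integration by parts then yields $\iint n(x)n(y)\,\mathfrak p\,\omega_x^\sharp s$. Symmetrize in $x$ and $y$. ∎

*Proof of part (c).* Let $\psi$ denote fixed smooth functions of $(t/L,x/L)$. Define $\theta_1^N=\vartheta/\varepsilon$, and define $\rho_1^N$ by
$$\mathbb EI_1(\psi)=N\varepsilon\int_{\mathbb T^3}\psi\rho_1^N.$$
We show that these satisfy (4) weakly, with errors $O(\varepsilon_2)$.

*The first equation.* The density $|\tilde\Psi|^2$ is transported by $v+2\nabla\operatorname{Im}S$. Therefore
$$\frac d{dt}\mathbb EI_1(\psi)=\mathbb EI_1(D\psi)+2\,\mathbb E\,\Gamma(I_1(\psi),\operatorname{Im}S).$$
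The contracted terms of $\Gamma$ have expectation $\int n\nabla\psi\cdot\nabla\operatorname{Im}\bar S$. The uncontracted ones have expectation $O(N\varepsilon\varepsilon_2/L)$. This follows from (17), and for $u$ from Lemma 8.1 and $\nabla\operatorname{Im}u\prec rw/L$. So the first equation of (4) holds.

*The second equation.* Subtract (3) at $X$ from (3) at $X\cup z$. By Proposition 5.3, the expression
$$iDS_z+\Delta_z^\rho S_z+\mathcal GS_z+2i\Gamma(\operatorname{Im}S,S_z)+(\nabla_zS_z)^2+\Gamma(S_z,S_z)-\sum_jV_\varepsilon(z-x_j)+g\rho(z)$$
is independent of $z$, up to $O(\varepsilon^2)$. The first four terms have expectation $iD\bar S+\Delta^\rho\bar S$.

Take the real part of the expectation and integrate against $n\psi$, where $\int\rho\psi=0$. The two quadratic terms are products as in Lemma 3.6, with $z$ shared and contracted. By (17), only the products of $u$ with itself survive. With
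$$V^{\rm e}=V_\varepsilon-\operatorname{Re}\big((\nabla_zu)^2+(\nabla_yu)^2\big),\qquad K_\psi=2\operatorname{Re}\int n\psi\,\nabla_zu(x,z)\cdot\nabla_zu(z,y)\,dz,$$
we obtain
$$\int n\psi\Big(D\operatorname{Im}\bar S+\int nV^{\rm e}\,dy-g\rho\Big)dz+\mathbb EI_1(g\rho\psi)-\mathbb EI_2(K_\psi)\prec N\varepsilon\varepsilon_2.\tag{18}$$

We evaluate two of these terms by freezing $\rho$, dropping $\hat m_\varepsilon$ and replacing Fourier sums by integrals. The integrals converge, and the errors are $O(\varepsilon\varepsilon_2)$ per particle. Write $U=U_\rho$ and $U^0=U^0_\rho$. By (10) and Lemma 8.1,
$$\int nV^{\rm e}\,dy-g\rho\simeq\frac{2\varepsilon}\rho\int k^2\big((U^0)^2-U^2\big)\frac{d^3k}{(2\pi)^3},$$
$$-\mathbb EI_2(K_\psi)\simeq\int n\psi\,\frac{2\varepsilon}\rho\int\frac{k^2U^3}{1+2U}\frac{d^3k}{(2\pi)^3}\,dz.$$
By (8), the two coefficients of $\varepsilon$ add up to
$$\frac g2\int\Big(\frac{k^2}{\omega_\rho}-1+\frac{g\rho}{k^2}\Big)\frac{d^3k}{(2\pi)^3}=\frac{g(2g\rho)^{3/2}}{6\pi^2}=\mu_1(\rho).$$
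So (18) is the second equation of (4), modulo constants. For $t\le0$ we have $\vartheta=0$, and (18) gives the initial value of $\rho_1^N$.

*Convergence.* Test against smooth solutions of the homogeneous system (4). This shows $\int\psi(\theta_1^N-\theta_1)\prec\varepsilon_2$ for each smooth $\psi$ of mean zero. By the uniform boundedness principle, $\nabla(\theta_1^N-\theta_1)$ is $\lesssim\varepsilon_2^{1/2}$ in some $H^{-m}(\mathbb T^3)$.

By Corollary 5.4, $\nabla\bar S$ is regular up to a negligible error. So by Lemma 3.5 all macroscopic derivatives of $\nabla\theta_1^N$ are $O(1)$, up to that error. Interpolation gives the uniform bound in (c).

*Failure of (2).* By Section 7, $\langle\varphi_t^{GP},\gamma_t\varphi_t^{GP}\rangle$ equals
$$\Big|\int\rho\,\exp\big(iN^{2\kappa-1}\theta_1^N\big)\Big|^2+o(1).$$
If $\theta_1(t)$ is not constant, some partial derivative of $\theta_1^N$ stays between two constants of the same sign on a fixed cube. Since $N^{2\kappa-1}\ge1$, the modulus of the integral stays away from $1$.

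Finally suppose that $\nabla\theta_1\equiv0$ on $[0,T]$. Then $g\rho_1=m(t)-\mu_1(\rho)$, with $m=\int\mu_1(\rho)>0$. The first equation of (4) becomes
$$\dot m+\big(m+\tfrac12\mu_1(\rho)\big)\operatorname{div}v=0.$$
So at each time $\operatorname{div}v$ has one sign, and therefore vanishes. As $v$ is a gradient, $v\equiv0$. ∎
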